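\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HG}{\mathcal{H}^n_\Gamma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Cylindrical uniform measures: rigidity and the structure of singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Preiss proved that an $n$-uniform measure which is close to a plane at infinity is flat. We prove the corresponding theorem for every cylinder $C\times\RR^{n-3}$ over a non-flat $3$-uniform cone, in all dimensions and codimensions: an $n$-uniform measure which is close to such a cylinder at infinity is congruent to it. This classifies the uniform measures whose tangent at infinity has $n-3$ translation symmetries. We deduce that the singular set of any uniform measure, and of any asymptotically optimally doubling measure, is a topological $(n-3)$-manifold outside a relatively closed set of dimension at most $n-4$.
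\end{abstract}

\section{Introduction}

A non-zero Radon measure $\mu$ on $\RR^d$ with support $\Sigma$ is \emph{$n$-uniform} if, after multiplication by a constant,
\[
\mu(B(x,r))=\omega_nr^n\qquad\text{for all }x\in\Sigma,\ r>0 .
\]
We always use this normalization. Uniform measures are the blow-up limits in every problem where regularity is deduced from the mass of balls. Preiss \cite{P} showed that each of them has a unique tangent measure at infinity, which is conical and $n$-uniform. His rectifiability theorem rests on the following fact.

\begin{theorem}[\cite{P}]\label{preiss}
If the tangent at infinity of an $n$-uniform measure $\mu$ on $\RR^d$ is sufficiently close to a flat measure, then $\mu$ is flat.
\end{theorem}

For $n\le2$ all uniform measures are flat \cite{P}. In codimension one, Kowalski and Preiss \cite{KoP} showed that the only other support is $\{x_1^2+x_2^2+x_3^2=x_4^2\}\times\RR^{n-3}$. Nimer \cite{N1} found infinitely many further $3$-uniform cones and classified the conical $3$-uniform measures in $\RR^5$. In general codimension the support is an analytic variety \cite{KiP}, it is uniformly rectifiable \cite{T}, and its singular set has dimension at most $n-3$ \cite{N2}. These results do not say whether a singular example can be smoothed or deformed, and they leave this open even for the Kowalski--Preiss cylinder placed in a larger space.

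By a \emph{cylinder} we mean a set $\Gamma\subset\RR^d$ congruent to $C\times\RR^{n-3}$, where $C$ supports a non-flat conical $3$-uniform measure. We write $\HG$ for Hausdorff measure on $\Gamma$. We do not assume that $\Gamma$ spans $\RR^d$.

\begin{theorem}\label{rigidity}
Let $\mu$ be an $n$-uniform measure on $\RR^d$ whose tangent at infinity is $\HG$ for a cylinder $\Gamma$. Then $\mu$ is a translate of $\HG$.
\end{theorem}

The cones $C$ are those of Nimer's construction (Lemma \ref{model}). Hence a uniform measure whose tangent at infinity has $n-3$ independent translation symmetries is either flat or a cylinder over one of Nimer's cones. For $n=3$ this hypothesis is empty. The next theorem is the analogue of Theorem \ref{preiss}.

\begin{theorem}\label{separation}
For each cylinder $\Gamma\subset\RR^d$ there is a weak neighborhood of $\HG$ such that every $n$-uniform measure whose tangent at infinity lies in this neighborhood is congruent to $\HG$.
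\end{theorem}

Recall from \cite{KT} that $\mu$ is \emph{asymptotically optimally doubling} if $\mu(B(x,sr))/\mu(B(x,r))\to s^n$ as $r\to0$, uniformly for $s\in[\frac12,1]$ and $x$ in compact subsets of $\Sigma$. Its singular set $\mathcal S$ consists of the points with a non-flat tangent measure.

\begin{theorem}\label{singular}
Let $n\geq3$, let $\mu$ be asymptotically optimally doubling, and let $\mathcal S_0$ be the set of points at which some tangent measure is supported on a cylinder. Then:
\begin{enumerate}
\item $\mathcal S_0$ is open in $\mathcal S$, and at each of its points all tangent measures have congruent supports.
\item $\mathcal S_0$ is locally Reifenberg flat of dimension $n-3$ with vanishing constant. In particular it is a topological $(n-3)$-manifold.
\item $\dim_{\mathcal H}(\mathcal S\setminus\mathcal S_0)\le n-4$.
\end{enumerate}
\end{theorem}

In codimension one, where the tangent measures are classified, these singular sets were studied by Lewis \cite{L} and by Badger and Lewis \cite{BL}. In general codimension, Nimer \cite{N3} proved that $\dim_{\mathcal H}\mathcal S\le n-3$. We do not classify uniform cones with fewer than $n-3$ translation symmetries.

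The proofs are by blow-up, in the spirit of Simon's work on cylindrical minimal cones \cite{S}. The main difficulty is that the linearized uniformity condition places no restriction on a displacement $z$ orthogonal to the span of $\Gamma$. The first condition on $z$ is quadratic, and it is coupled to an unknown second order displacement inside the span.

Two observations overcome this. The first is that the Gaussian kernel of $\Gamma$ can be computed exactly. The unknown displacement can then be eliminated, and what remains is a sequence of identities whose leading terms are sums of squares. The second is that $z$ also solves a linear system with analytic coefficients, so it is meromorphic. Its singularities therefore have integer orders, and the sums of squares exclude each order.

Section 2 describes the cylinders. In Section 3 we derive the limit equation, and in Section 4 we classify its solutions. The three theorems are proved in Section 5. The removal of the singularities of $z$ is carried out in the Appendix.

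\section{Preliminaries}

\subsection{Uniform measures}

An $n$-uniform measure is $\mathcal H^n$ restricted to its support, which is $n$-rectifiable \cite{P,KoP} and is the zero set of an analytic function \cite{KiP}. A sequence of such measures whose supports meet a fixed ball has a subsequence converging to an $n$-uniform measure, and the supports converge locally in Hausdorff distance. If $\Sigma,\Sigma'$ support $n$-uniform measures and $O$ is open, comparing the masses of small balls shows that
\begin{equation}\label{fill}
\Sigma\cap O\subset\Sigma'\quad\Longrightarrow\quad\Sigma\cap O\text{ is open and closed in }\Sigma'\cap O .
\end{equation}
Let $G_t(x)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$, so that $G_t*\mu=1$ on $\Sigma$. Let $\mu_\epsilon$ be the $n$-uniform measure on $\epsilon\Sigma$.

\begin{theorem}[{\cite[Theorem 3.6]{P}}]\label{moments}
There are polynomials $P_j$ of degree at most $2j$, vanishing on $\Sigma$, such that $G_t*\mu\sim1+\sum_{j\ge1}t^{-j}P_j$ as $t\to\infty$, in the sense of asymptotic expansions of each Taylor coefficient. In particular, for every polynomial $P$, the integral $\int Pe^{-|x|^2}d\mu_\epsilon$ has an asymptotic expansion in integer powers of $\epsilon$.
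\end{theorem}

The next lemma follows from Theorem \ref{preiss} by stopping at the first scale where flatness is lost.

\begin{lemma}[\cite{PTT,T,N3}]\label{flat}
Let $\mu_i$ be $n$-uniform measures with $0$ in their supports, or normalized blow-ups of an asymptotically optimally doubling measure about a convergent sequence of points of its support. If $\mu_i$ converges to a flat measure, then every limit of normalized rescalings of $\mu_i$ about $0$ at scales $\rho_i\le1$ is flat.
\end{lemma}

In particular, singular points of $\mu_i$ cannot converge to a point where the limit has a flat tangent. We also use the \L ojasiewicz inequalities, curve selection and stratification for subanalytic sets \cite{BM}.

\subsection{Cylinders}

\begin{lemma}\label{model}
The support of a non-flat conical $3$-uniform measure is congruent to
\[
C=\{(r\omega/\sqrt N,\,r\xi_a):r\ge0,\ \omega\in\Sp^2,\ 1\le a\le N\},
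\]
where $N\geq2$, the $\xi_a$ span a space $\RR^\ell$, and $f_a=(N^{-1/2},\xi_a)$ are unit vectors with the following property. If $h=2/N$, then for each $a$ the numbers $\tau_{ab}=\ip{f_a}{f_b}$ run through $1,1-h,\dots,-1+h$.
\end{lemma}

\begin{proof}
By \cite[Section 3]{N1}, the link of the cone is a finite disjoint union of round $2$-spheres $S_b$, and for each $x$ in the link the function $\ip x\cdot$ pushes area forward to the constant density $2\pi$ on $[-1,1]$. Let $r_b$ be the radius of $S_b$, and let $\pi_b$ be the projection onto the linear $3$-plane parallel to it. By Archimedes' theorem, $S_b$ contributes the density $2\pi r_b/|\pi_bx|$ on an interval. Hence $|\pi_bx|\ge r_b$.

Fix $a$. Suppose that the intervals of some translates of $S_a$ tile $[\tau,1]$ for all $x\in S_a$, with $\tau>-1$. This holds at the start with $S_a$ alone. Then some other sphere has $\max_{S_b}\ip x\cdot=\tau$ for an open set of $x\in S_a$, hence for all $x\in S_a$ by analyticity. At a maximizing pair $(x,x')$, the Hessian of the inner product on $S_a\times S_b$ is
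\[
2\ip uv-r_a^{-1}|\pi_ax'|\,|u|^2-r_b^{-1}|\pi_bx|\,|v|^2\le-|u-v|^2 .
\]
For every $u$ it vanishes at some $v$. So the two tangent planes agree and $|\pi_bx|=r_b$. Since $x$ is arbitrary, $S_b$ is a translate of $S_a$. By induction all the spheres are translates, and their intervals tile $[-1,1]$.
\end{proof}

This is the condition of distance symmetry in \cite{N1}, where it is shown to be sufficient. The index $\bar a$ with $\tau_{a\bar a}=-1+h$ has $\xi_{\bar a}=-\xi_a$. Thus $N$ is even, the value $0$ occurs among the $\tau_{ab}$, and
\[
\tau_{a\bar b}=h-\tau_{ab}.
\]

Put $k=n-3$ and $\Gamma=C\times\RR^k\subset L=\RR^{3+\ell}\times\RR^k\subset\RR^d$. The \emph{spine} is $\{0\}\times\RR^k$, and $\Gamma^*$ is its complement in $\Gamma$. We use the parametrizations
\[
F_a(r,y,\omega)=(r\omega/\sqrt N,\,r\xi_a,\,y),\qquad(r,y)\in\RR^{1+k},
\]
allowing $r<0$, so that $F_a(-r,y,-\omega)=F_{\bar a}(r,y,\omega)$. We call $\{r=0\}\subset\RR^{1+k}$ the \emph{wall} and write $\varphi_a=\varphi\circ F_a$. A normal vector to $\Gamma^*$ in $L$ at $F_a(r,y,\omega)$ has the form $(V^0\omega,V',0)$ with $(V^0,V')\perp f_a$. We identify it with $V=(V^0,V')$ and put
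\[
e=\sqrt N\,V^0,\qquad V^{[\tau]}=\sum_{b:\,|\tau_{ab}|=\tau}\ip{f_b}V\qquad(\tau=0,h,\dots,1-h).
\]

\begin{lemma}\label{telescope}
\begin{enumerate}
\item If $\phi(-\tau)=-\phi(\tau)$ for $|\tau|<1$ and $\phi(h-\tau)=hc-\phi(\tau)$ for all $\tau\in\{1,1-h,\dots,-1+h\}$, then $\phi(\tau)=c\tau$.
\item We have $\sum_\tau V^{[\tau]}=e$, and the numbers $V^{[\tau]}$ determine $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $\phi(0)=0$ and $\phi(\tau+h)=\phi(\tau)+hc$. The identity in (2) holds because $\sum f_b=(\sqrt N,0)$. If all $V^{[\tau]}$ vanish, apply (1) to $\phi(\tau_{ab})=\ip{f_b}V$ with $c=e=0$.
\end{proof}

From now on $\Delta$ is the Laplacian in $(r,y)$. Let $B_i=\frac1{i!}\prod_{j<i}(-\Delta_\omega-j(j+1))$. On spherical harmonics of degree $l$ it acts by $\lambda_i=\frac{(l+i)!}{i!\,(l-i)!}$ if $i\le l$, and by $0$ otherwise. For such a harmonic $Y$, the Funk--Hecke formula gives
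\[
\int_{\Sp^2}e^{-\kappa(1-\omega\cdot\omega')}Y(\omega')\,d\omega'=\frac{2\pi}\kappa\sum_i\frac{\lambda_i}{(2\kappa)^i}\left[(-1)^iY(\omega)-e^{-2\kappa}Y(-\omega)\right].
\]
For $x=F_a(r,y,\omega)$ and $x'=F_b(r',y',\omega')$ we have
\[
|x-x'|^2=r^2(1-\tau_{ab}^2)+(r'-\tau_{ab}r)^2+|y-y'|^2+\tfrac2Nrr'(1-\omega\cdot\omega').
\]
Take $\kappa=rr'/2Nt$, and regard the antipodal term as a contribution from $r'<0$. This yields
\begin{gather}
\int G_t(x-x')\varphi(x')\,d\HG(x')=\sum_be^{-r^2(1-\tau_{ab}^2)/4t}K^b\varphi,\label{gauss}\\
K^b\varphi=\frac1r\sum_{i\ge0}\Big(-\frac{Nt}r\Big)^i\big[e^{t\Delta}(r^{1-i}B_i\varphi_b)\big](\tau_{ab}r,y,\omega).\label{K}
\end{gather}
The formula is exact when $\varphi$ contains finitely many harmonics and the integrals converge. For any smooth $\varphi$ we also read \eqref{K} as a formal power series in $t$. Taking $\varphi=\ip\cdot V/2t$, we find that the derivative of $G_t*\HG$ at $x$ in a normal direction $V$ is
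\begin{equation}\label{D}
D(x,t)V=-\frac er+\sum_{0\le\tau<1}e^{-r^2(1-\tau^2)/4t}\Big(\frac1r+\frac{\tau^2r}{2t}\Big)V^{[\tau]} .
\end{equation}

\section{The limit equation}

\subsection{Compactness}

Near $\Gamma^*$ write $x=\Pi x+V+z$, where $\Pi$ is the nearest point projection, $V\in L$ and $z\in L^\perp$. A \emph{Whitney ball} is a ball $B(x,cr)$, where $x\in\Gamma^*$ has distance $r$ from the spine and $c=c(\Gamma,d)$ is small.

\begin{lemma}\label{mass}
Let $\mu$ be $n$-uniform, and let $B$ be a Whitney ball meeting $\Sigma$. If
\[
\mathcal E=r^{-n}\int_{20B}\big(|V|/r+|z|^2/r^2\big)\,d\mu
\]
is small enough, then $\Pi(\Sigma\cap20B)\supset\Gamma\cap10B$ and $|\Pi_*(\mu|_{20B})-\HG|(2B)\le C\mathcal Er^n$.
\end{lemma}

\begin{proof}
By compactness and \eqref{fill}, $\Sigma$ is Hausdorff close to $\Gamma$ in $19B$. By Lemma \ref{flat} it is Reifenberg flat at all smaller scales in $18B$. The topological disk theorem \cite{R} and a degree argument give the first assertion. The Jacobian of $\Pi$ on $\Sigma$ is at most $1+C|V|/r$. So by the area formula the negative part of $\Pi_*\mu-\HG$ in $10B$ has mass $O(\mathcal Er^n)$.

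Choose $x\in\Sigma\cap2B$ with $|V|/r+|z|^2/r^2\le C\mathcal E$, and a radial cutoff $\psi$ equal to $1$ on $B(0,5cr)$ and supported in $B(0,6cr)$. Uniformity gives $\psi*\mu(x)=\psi*\HG(\Pi x)$. Moreover,
\begin{equation}\label{distance}
|x-x'|^2=|\Pi x-\Pi x'|^2+2\ip{\Pi x-\Pi x'}{V(x)-V(x')}+|z(x)-z(x')|^2+|V(x)-V(x')|^2 .
\end{equation}
Hence $\psi*(\Pi_*\mu-\HG)(\Pi x)=O(\mathcal Er^n)$, which bounds the positive part.
\end{proof}

The conclusion shows that $\Sigma$ meets the adjacent Whitney balls. The lemma can therefore be applied along chains of balls for as long as $\mathcal E$ stays small. Beyond that point we use the trivial bound $Cr^n$.

\begin{definition}
A \emph{solution} consists of a smooth map $z:\Gamma^*\to L^\perp$, a smooth normal field $V$ in $L$ and a smooth function $m$, such that
\begin{equation}\label{L}
\int\Big[\psi\,m(x')+\psi'\cdot\big(2\ip{x-x'}{V(x)-V(x')}+|z(x)-z(x')|^2\big)\Big]\,d\HG(x')=0
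\end{equation}
for all $x\in\Gamma^*$ and $\psi\in C_c^\infty([0,r(x)^2))$. Here $\psi$ and $\psi'$ are evaluated at $|x-x'|^2$.
\end{definition}

We record one fact about \eqref{L}. Suppose that $\int\psi'\cdot(2\ip{x-x'}{V_*}+q_*)\,d\HG=0$ for all these $\psi$. The Gaussian version of this integral is $D(x,t)V_*-q_*/4t$. So \eqref{D} gives $q_*=0$, $e_*=0$ and $V_*^{[\tau]}=0$ for $\tau>0$, and then $V_*=0$ by Lemma \ref{telescope}. Consequently:
\begin{equation}\label{solve}
\begin{gathered}
\text{finitely many instances of \eqref{L} express $V(x)$ and $|z(x)|^2$}\\
\text{through smooth averages of $m,V,|z|^2$ and $z(x)\cdot z$ at scale $r(x)$.}
\end{gathered}
\end{equation}

\begin{proposition}\label{compact}
Let $\mu_i\to\HG$ be $n$-uniform and let $\eta_i\to0$. Suppose that $\int_B(|V|+|z|^2)\,d\mu_i=O(\eta_i)$ on each Whitney ball. Along a subsequence, $z/\sqrt{\eta_i}$ and $V/\eta_i$ converge locally uniformly, and $(\Pi_*\mu_i-\HG)/\eta_i$ converges weakly, to a solution $(z,V,m)$.
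\end{proposition}

\begin{proof}
By Lemma \ref{mass} the last sequence has a weak limit $m$, which is for now a measure. Insert \eqref{distance} into the uniformity condition at $x_i\in\Sigma_i$. If $|V|+|z|^2\gg\eta_i$ at $x_i$, dividing by this quantity contradicts the fact just recorded. So $z/\sqrt{\eta_i}$ and $V/\eta_i$ are locally bounded.

Let $z,V,q$ be the weak limits of $z/\sqrt{\eta_i}$, $V/\eta_i$ and $|z|^2/\eta_i$. Every pair $(z_*,V_*)$ of limit values at $x$ satisfies \eqref{L}, with the weak limits used in the variable $x'$. Let $K_t$ be convolution on $\Gamma$ with $G_t$, cut off near the diagonal, and let $K_0=I$. Average the equation against $\chi^2$, where $\chi\in C_c^\infty(\Gamma^*)$, and move the kernel onto $\chi^2$ in all linear terms. We find that $\int\chi^2z\cdot K_tz$ has a Taylor expansion of every order at $t=0$, with constant term $\int\chi^2q$. In particular $q=|z|^2$.

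In a chart, $K_t$ has symbol $F(x,\sqrt t\,\xi,\sqrt t)$. Here $F$ is smooth, rapidly decreasing in its second argument and even in the last two together, and $F(x,\xi,0)=e^{-|\xi|^2}$. Put $\Lambda^2=1+(1-e^{-t|\xi|^2})/t$. Then $R_t=t^{-j}\sum_{i=0}^j(-1)^i\binom jiK_{it}$ has symbol $\Lambda^{2j}$, modulo symbols of order $\Lambda^{2j-1}$, uniformly in $t$. The Taylor expansion shows that $\int\chi^2z\cdot R_tz$ is bounded. If $z\in H^{j-1}_{loc}$, the symbolic calculus \cite[Chapter 18]{H} gives
\[
\|\Lambda^j(\chi z)\|^2\le C+C\|\Lambda^j(\chi z)\|.
\]
Letting $t\to0$ gives $z\in H^j_{loc}$. So $z$ is smooth, and so is $V$ by \eqref{solve}. Shrinking the kernel in \eqref{L} then shows that $m$ is smooth and that $z_*=z(x)$. Finally $V_*=V(x)$ by \eqref{solve}.
\end{proof}

\subsection{The equations on the sheets}

The critical points of $|x-\cdot|^2$ on $\Gamma^*$ are the points $F_b(\tau_{ab}r,y,\omega)$ with $\tau_{ab}\ne0$. They are nondegenerate, with critical values $r^2(1-\tau_{ab}^2)$. Since $\psi$ is arbitrary in \eqref{L}, the stationary phase series at each critical value add up to zero. These series are given by \eqref{K}.

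Put $\tilde m=m-2e/r$, and let $\tilde K^b$ be \eqref{K} with an extra factor $1-i$ in the sum. We have $\ip x{V(x')}=r\ip{f_a}{V_b}-r(1-\omega\cdot\omega')e_b/N$, and the factor $1-\omega\cdot\omega'$ is produced by differentiating in $\kappa$. For $\tau=h,2h,\dots,1$ we obtain the identity of formal series
\begin{multline}\label{E}
\sum_{b:\,|\tau_{ab}|=\tau}\Big\{K^b\tilde m+\tilde K^b(e/r)+\frac r{2t}K^b\ip{f_a}V-\frac1{4t}K^b|z(x)-z|^2\\
+\Big(\frac1r+\frac{\tau^2r}{2t}\Big)\ip{f_b}{V_a}-\frac{\tau_{ab}e_a}r\Big\}=0 .
\end{multline}
For $\tau=1$ the constant term says that $\tilde m=\frac12|\nabla z|^2$.

Let $\av$ be the average over $\omega$, and put $(z,z')=\sum_a\av(z_a\cdot z_a')$. Define
\begin{gather*}
Q=r(z,z),\qquad\bar e=\sum_a\av e_a,\qquad\bar m=\sum_a\av\tilde m_a,\qquad w=r\bar m+\bar e,\\
g_i=N^{i/2}r^{1-i}B_i^{1/2}z,\qquad\Theta_j=\sum_{i=0}^j\frac{(-1)^i(g_i,\Delta^{j-i}g_i)}{(j-i)!},\qquad\Psi_j=\frac{\Theta_j}r-\frac{\Delta^jQ}{2\cdot j!}.
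\end{gather*}
Averaged and summed over $a$, the case $\tau=1$ of \eqref{E} reads
\[
r^{-1}\sum t^j\Theta_j=\tfrac12(Q+e^{t\Delta}Q)-2t(e^{t\Delta}w-\bar e).
\]
Therefore
\begin{equation}\label{rec}
\Psi_2=-2\Delta w,\qquad j\Psi_{j+1}=\Delta\Psi_j\quad(j\ge2).
\end{equation}
The second relation involves only $z$.

For $\tau<1$ put $\phi_\tau=r\sum_a\av V_a^{[\tau]}$. The identification of $F_a$ with $F_{\bar a}$ makes $w$, $Q$ and each $\sum_{\tau_{ab}=s}\av\ip{f_b}{V_a}$ odd in $r$. So the averaged and summed form of \eqref{E} is
\begin{equation}\label{F}
(e^{t\Delta}\phi_\tau)(\tau r,y)+\Big(\tau^2+\frac{2t}{r^2}\Big)\phi_\tau(r,y)+\sum_{a,b:\,|\tau_{ab}|=\tau}\av(z_a\cdot K^bz)=0 .
\end{equation}

\subsection{Global solutions}

Equation \eqref{L} only involves balls that miss the spine. We also need
\begin{equation}\label{J}
J(x,t)=\int G_t(x-x')\Big[m(x')-\frac{2\ip{x-x'}{V(x)-V(x')}+|z(x)-z(x')|^2}{4t}\Big]d\HG(x').
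\end{equation}
In the proof of Theorem \ref{rigidity}, $J$ will vanish only modulo terms coming from the spine. To describe them, consider formal series $H=\sum t^{-s}(\log t)^jp_{s,j}(y)$ with polynomial coefficients, exponents $s\to+\infty$ and $j$ bounded. Let $\mathcal W$ be the span of the series $t^{i+1/2}H$, where $i\in\mathbb Z$ and $\partial_tH=\Delta_yH$.

\begin{definition}
A solution is \emph{global} if one of the following holds.
\begin{itemize}
\item[(G1)] The functions $|z|^2$, $|V|$, $|m|$ define tempered measures on $\Gamma$, and $J\equiv0$.
\item[(G2)] The data $z,V,m$ are homogeneous, with at most polynomial growth (in the mean) at the spine. There is a finite dimensional space $\mathcal W_0\subset\mathcal W$ such that, for each $x=F_a(r,y,\omega)$, the expansion of $e^{r^2/4t}J(x,t)$ at $t=\infty$ belongs to $\mathcal W_0(y)=\{H(y,\cdot):H\in\mathcal W_0\}$.
\end{itemize}
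\end{definition}

In (G2), $J$ is defined by extending $z,|z|^2,V,m$ across the spine as distributions which are homogeneous up to a logarithmic term at the origin \cite[Section 3.2]{H}. Its expansion at $t=\infty$ then converges for all $t>0$. Two such extensions differ by a distribution on the spine, so the choice only affects $\mathcal W_0$.

The half-integer powers in $\mathcal W$ reflect the odd codimension of the spine in $\Gamma$. They let us separate these terms from all others, although the series in $\mathcal W$ may diverge. The argument is modeled on the $V$-filtration of Kashiwara and Malgrange \cite{K}.

\begin{lemma}\label{sep}
Let $G(x,t)$ be analytic for $x$ in an open subset of $\Gamma^*$ and $t>0$. Suppose that it is the sum of an expansion at $t=\infty$ which has analytic coefficients and lies in $\mathcal W_0(y)$ for each $x$. Suppose also that $G=e^{c/t}t^s(G_0(x)+o(1))$ as $t\to0$, where $G_0\not\equiv0$ and $c=c(r)\ge0$, and that this formula can be differentiated in $y$ and $t$. Then $c=0$ and $s\in\frac12+\mathbb Z$.
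\end{lemma}

\begin{proof}
Let $\mathbb K$ be the field of meromorphic germs at a point, and let $R=\mathbb K[\partial_y][t]$. This ring is left Noetherian and $t$ is central. By Cramer's rule, for some integer $i$ the function $G'=t^{i-1/2}G$ belongs to the $R$-module $M$ generated by finitely many formal solutions $H$ of the heat equation. Since $t\partial_tH=t\Delta_yH$, we have $t\partial_tM\subset tM$.

The submodule $M'=\sum_jR(t\partial_t)^jG'$ is finitely generated. So for some $j$,
\[
(t\partial_t)^jG'\in\sum_{j'<j}R(t\partial_t)^{j'}G'.
\]
Comparing orders of growth as $t\to0$ gives $c=0$.

The increasing sequence of submodules $\{u\in M:t^ju\in M'\}$ stabilizes. Hence $M'\cap t^jM\subset tM'$ for large $j$. It follows that $\prod_{0\le j'<j}(t\partial_t-j')G'\in tM'$. Comparing leading terms shows that $s+i-\frac12$ is one of $0,\dots,j-1$.
\end{proof}

\begin{proposition}\label{mero}
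In a global solution, $z_a$ and $V_a$ are quotients of analytic functions on $\RR^{1+k}\times\Sp^2$.
\end{proposition}

\begin{proof}
Let $Z=G_t*(z\HG)$. Then
\[
J=U(x,t)+D(x,t)V(x)+\frac{z(x)\cdot Z(x,t)}{2t}-\frac{|z(x)|^2}{4t},
\]
where $U$ and $Z$ are entire in $x$. Regard $z(x)$, $|z(x)|^2$ and $V(x)$ as independent unknowns. Then (G1), or (G2) with the element of $\mathcal W_0$ as a further unknown, is a linear system with analytic coefficients on $\RR^{1+k}\times\Sp^2$.

Where the rank is maximal, the homogeneous system has a meromorphic basis of solutions $(z_*,q_*,V_*)$. For each of them the expansion of $DV_*+z_*\cdot Z/2t-q_*/4t$ in powers of $t$ at $t=0$ vanishes; in case (G2) this follows from Lemma \ref{sep}. Its first term gives
\begin{equation}\label{extra}
2z_*\cdot z(x)=q_* .
\end{equation}
If $z_*=0$, then \eqref{D} and Lemmas \ref{sep} and \ref{telescope} give $q_*=0$ and $V_*=0$.

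Add the equations \eqref{extra} to the system. The difference of two solutions now has $z_*\cdot z_*=0$. So the enlarged system determines $z(x)$ and $V(x)$, and Cramer's rule applies.
\end{proof}

We say that $z$ is \emph{regular} at a point of $\RR^{1+k}$ if near that point $z$ and all the $g_i$ are smooth. On the wall this means that $z$ is smooth and that its Taylor coefficient of $r^j$ contains only harmonics of degree at most $j+1$.

\begin{lemma}\label{zero}
Consider a global solution for which $z$ is regular, and $r^MV$ is smooth, near $(0,y_0)$. Integrate \eqref{E} against a spherical harmonic, and possibly sum over $a$. Suppose that for $0\le\tau\le1$, after grouping opposite values of $\tau_{ab}$, the operator $e^{t\Delta}$ acts only on functions that are smooth near $(0,y_0)$. Then the resulting identity also holds for $\tau=0$ and $y$ near $y_0$.
\end{lemma}

\begin{proof}
Near $(0,y_0)$ we extend the data across the spine by Hadamard's finite part in $r$. Let $J^\natural$ be the corresponding combination of the functions $J\circ F_a$. Up to the factor $t^{-n/2}$, it is the Laplace transform of a tempered distribution $\sigma$ in the variable $R=|x-x'|^2$. By \eqref{L}, $\sigma=0$ for $R<r^2$.

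Data supported away from $(0,y)$ contribute a function that is smooth near $R=r^2$. Near $(0,y)$ we may replace $z(x')$ by its Taylor polynomial in $r'$, which changes $\sigma$ by a function of arbitrarily high regularity. Only finitely many harmonics remain, so \eqref{gauss} is exact. Its terms with $\tau_{ab}\ne0$ are again smooth near $R=r^2$, because they involve means of smooth functions over spheres of positive radius. The total smooth part vanishes for $R<r^2$, so it is flat at $r^2$.

Hence $e^{r^2/4t}J^\natural$ is asymptotic to the series for $\tau=0$. This series has integer powers of $t$, so it vanishes by (G1) or by Lemma \ref{sep}.
\end{proof}

The main technical step is the following theorem, which is proved in the Appendix. Here ``generic'' means outside a proper analytic subset.

\begin{theorem}\label{regular}
In a global solution, $z$ is regular everywhere. For generic $y$, the functions $r^MV$ (for some $M$), $w$ and $\phi_\tau$ are smooth near $(0,y)$, and \eqref{F} holds also for $\tau=0$.
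\end{theorem}

\section{Classification of global solutions}

\begin{lemma}\label{wall}
In a global solution, $z_a(0,y,\omega)$ does not depend on $a$ or $\omega$.
\end{lemma}

\begin{proof}
Take $y$ generic. By regularity $z_a(0,y,\omega)=u_a+M_a\omega$, with $u_{\bar a}=u_a$ and $M_{\bar a}=-M_a$. Let $\alpha_\tau$ and $\beta_\tau$ be the sums of $u_a\cdot u_b$ and of $\av(M_a\omega\cdot M_b\omega)$ over the pairs with $\tau_{ab}=\tau$. Then $\alpha_{-\tau}=\alpha_{\tau+h}$, $\beta_{-\tau}=-\beta_{\tau+h}$, $\alpha_\tau\le\alpha_1$ and $|\beta_\tau|\le\beta_1$.

Take the coefficients of $t^0r^0$ and $t^1r^{-2}$ in \eqref{F}. For $\tau=0$ they give $\beta_0=0$, so $\beta_h=0$. This settles the case $N=2$. For $\tau>0$ they give $\phi_\tau(0,y)=N(\beta_\tau-\beta_{\tau+h})$ and
\[
\tau(\alpha_{\tau+h}-\alpha_\tau)=\tau(\beta_\tau+\beta_{\tau+h})+N(1+\tau^2)(\beta_\tau-\beta_{\tau+h}).
\]
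Summing over $\tau=h,\dots,1-h$ yields
\[
0\le h\sum_{\tau=h}^{1-h}(\alpha_1-\alpha_\tau)=3\sum_{\tau=2h}^{1-h}(2\tau-h)\beta_\tau-(2N-5+3h)\beta_1\le-\frac N2\beta_1,
\]
because the coefficients $3(2\tau-h)$ add up to $3N/2-6$. So all $M_a$ vanish and all $u_a$ agree.
\end{proof}

Next we solve the finite systems that arise when \eqref{E} is expanded in powers of $r$.

\begin{lemma}\label{modes}
Let $V_a=r^jY(\omega)v_a$, where $j\le1$ is an integer and $Y$ is a spherical harmonic of degree $l$. Suppose that \eqref{E} holds for $\tau>0$, and also for $\tau=0$ if $j\ge0$ and $l\le1$.
\begin{enumerate}
\item If $z=0$, then $V$ is the normal part of a Killing field of $\RR^{3+\ell}$. In particular $V=0$ if $j<0$ or $l\ge2$.
\item If $j=1$, $Y=1$ and $z_a=ru_a$, then $z$ is the restriction of a linear map.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $e_a=\sqrt Nv_a^0$, and note that $v_{\bar a}=(-1)^{j+l}(-v_a^0,v_a')$. All sums over $b$ below are over $|\tau_{ab}|=\tau<1$. When $z=0$, the coefficients of $t$ and $t^2$ in \eqref{E} for $\tau=1$ give, for any solution,
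\begin{equation}\label{harm}
\Delta e=0,\qquad B_2e=0 .
\end{equation}

\emph{The case $j<0$ or $l\ge2$.} By \eqref{harm}, $e=0$. For $0<\tau<1$, equation \eqref{E} at $r=1$ has the form
\[
\sum_{i\le l}(-Nt)^i\lambda_i\psi_i\,(e^{t\Delta}r^{1+j-i})(\tau)+(\tau^2+2t)v_a^{[\tau]}=0,
\]
where the number $\psi_i$ depends only on the parity of $i$. The coefficients of $t^0$ and $t^1$ give $v_a^{[\tau]}=-\tau^{j-1}\psi_0$ and $N\tau\lambda_1\psi_1=(j+2)(j-1)\psi_0$. By Lemma \ref{telescope} it suffices to show that $\psi_0=0$. Otherwise the coefficient of $t^2$ gives
\[
j(j-1)(j^2+3j-2)=N^2\tau^2(l-1)l(l+1)(l+2).
\]
This is impossible if $j\in\{0,1\}$ and $l\ge2$, or if $-3\le j\le-1$. Let $j=-s\le-4$. Since $N\tau\ge2$, the equation forces $l\le s-2$. Write $x^{\underline i}=x(x-1)\cdots(x-i+1)$. For $M\ge\max(2,l)$, the coefficient of $t^M$ gives
\[
\sum_{i\le l}\frac{(-N\tau)^i\lambda_i\psi_i}{(s-2+i)!}\,M^{\underline i}\,(2M+s-2-i)^{\underline{l-i}}=0 .
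\]
This is a polynomial identity in $M$, and $M=0$ gives $\psi_0=0$.

\emph{The case $j=0$, $l=0$.} The coefficient of $t^0$ says that $\phi(\tau_{ab})=\ip{f_b}{v_a}+e_b$ is odd. By Lemma \ref{telescope} it equals $e_a\tau_{ab}$. Thus $\ip{f_b}{v_a-e_af_a}=-e_b$. So $v_a-e_af_a$ is a vector of $\RR^\ell$ independent of $a$, and $V$ is a translation.

\emph{The case $j=0$, $l=1$.} Put $p_{ab}=\ip{\xi_a}{v_b'}$. The coefficient of $t^0$ says that $\ip{f_b}{v_a}-Np_{ab}$ is odd in $\tau_{ab}$, so it equals $e_a\tau_{ab}$. That is, $Np_{ab}-p_{ba}=-e_a\ip{\xi_a}{\xi_b}$, whence
\[
p_{ab}=-\frac{(Ne_a+e_b)(N\tau_{ab}-1)}{N(N^2-1)} .
\]
Let $\tau_{ab}=\tau>0$ and $\tau_{ac}=\tau+h$. The coefficient of $t^{-1}$ becomes
\[
0=(N\tau+1)p_{ab}-(N\tau-1)p_{ac}+\frac{e_b-e_c}N=\frac{e_b-e_c}N\Big(1-\frac{N^2\tau^2-1}{N^2-1}\Big).
\]
Since also $e_{\bar b}=e_b$, all the $e_b$ agree, and $v_b'=-e_b\xi_b/(N-1)$. This is a translation in $\RR^3$.

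\emph{The case $j=1$, $l=1$.} The coefficients of $t^{-1}$ and $t^0$ together give $\sum_b\tau_{ab}\ip{\xi_a}{v_b'}=0$. Since $v_{\bar b}'=v_b'$, all the $v_b'$ agree. This is a rotation mixing $\RR^3$ and $\RR^\ell$.

\emph{The case $j=1$, $Y=1$, $z_a=ru_a$.} Put
\[
\tilde v_a=v_a-\tfrac12|u_a|^2f_a,\qquad\tilde e_a=e_a-\tfrac12|u_a|^2,\qquad\delta_{ab}=u_a\cdot u_b+\ip{f_a}{\tilde v_b}+\ip{f_b}{\tilde v_a}.
\]
The coefficients of $t^{-1}$ and $t^0$ give $\sum_b\delta_{ab}=0$ and $\sum_b\tau_{ab}\tilde e_b=0$. Since $\tilde e_{\bar b}=\tilde e_b$, all the $\tilde e_b$ equal one number $\tilde e$. Since $u_{\bar b}=-u_b$, we have $\delta_{a\bar b}=2h\tilde e-\delta_{ab}$. Lemma \ref{telescope} gives $\delta_{ab}=2\tilde e\tau_{ab}$. But $\delta_{aa}=0$, so $\tilde e=0$ and $\delta=0$.

If $\sum c_af_a=0$, it follows that $|\sum c_au_a|^2=0$. So $u_a$ is a linear function of $f_a$, and hence of $\xi_a$, which proves (2). If $u=0$, then $v_a$ is a skew linear function of $f_a$ with $v_a^0=0$. This is a rotation of $\RR^\ell$.
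\end{proof}

\begin{proposition}\label{linear}
Let $(0,V,m)$ be a global solution. Suppose that $V$ is homogeneous of degree less than $1$, or that $|V|\le C(1+|x|)^{3/2}$. Then $V$ is the normal part of a Killing field of $L$.
\end{proposition}

\begin{proof}
Fix a generic $y$, and consider one spherical harmonic component of $V$. Its lowest Laurent coefficient in $r$ satisfies the equations of Lemma \ref{modes}, because derivatives in $y$ enter only two orders later. So $V$ has no pole on the wall. For $0<\tau<1$, the coefficient of $t^{-1}$ in \eqref{E} is
\begin{equation}\label{top}
\tau^2V_a^{[\tau]}(r,y)+\sum_{b:\,|\tau_{ab}|=\tau}\tau_{ab}\ip{f_a}{V_b(\tau_{ab}r,y)}=0 .
\end{equation}
If $l\ge2$, then $e=0$ by \eqref{harm}. If $l\le1$, Lemma \ref{zero} applies and shows that $V_a^{[0]}$ is affine in $r$. In both cases Lemma \ref{telescope} expresses $V(r,y)$, up to an affine function of $r$, as a constant linear combination of values $V(\tau r,y)$ with $|\tau|\le1-h$. Apply this repeatedly to a Taylor remainder of high order. The remainder must vanish, so $V$ is a polynomial in $r$ of bounded degree. Its coefficients are smooth in $y$, since $V$ is smooth for $r\ne0$.

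Under either hypothesis, $V=v_0(y)+rv_1(y)$. By Lemma \ref{modes}, $v_0(y)$ is a translation and $rv_1(y)$ is a rotation of $\RR^{3+\ell}$. The coefficient of $t^0r^{1+j}$ in \eqref{E} gives $\sum_b\tau_{ab}^{1+j}\ip{f_a}{\Delta_yv_{j,b}}=0$. Together with \eqref{top}, \eqref{harm} and Lemma \ref{telescope}, this gives $\Delta_yv_j=0$. By the growth hypothesis $v_0$ is affine and $v_1$ is constant.
\end{proof}

\begin{proposition}\label{liouville}
Let $(z,V,m)$ satisfy (G1), with $|z|+|V|\le C(1+|x|)^{3/2}$. Then $z$ is the restriction of an affine map on $L$.
\end{proposition}

\begin{proof}
By Theorem \ref{regular} and Lemma \ref{wall}, $w$ is locally bounded. It solves $\Delta w=-\Psi_2/2$ off an analytic set of codimension two, hence everywhere. The integrals of $|z|^2$, $r^2\bar m$ and $|rw|$ over large balls grow polynomially. By Claim \ref{energy} of the Appendix with $j$ large, $g_0=rz$ is a polynomial in $(r,y)$. The growth bound and Lemma \ref{wall} give $z_a=z^0(y)+rz_a^1(\omega)$, with $z^0$ affine.

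We may subtract from $z$ any affine map with linear part $A$. Indeed, this changes $|z(x)-z(x')|^2$ by $-2\ip{x-x'}{T(x)-T(x')}$, where $T=A^*(z-\frac12Ax)$. The normal part of $T$ is absorbed in $V$, and the divergence of its tangential part is absorbed in $m$. So assume that $z^0=0$.

The functions $g_2$ and $\Theta_2=(g_2,g_2)$ are now independent of $(r,y)$. Since $\Psi_2$ is smooth, $g_2=0$. Thus $z_a=r(u_a+M_a\omega)$, with $M_{\bar a}=M_a$. Define $\alpha_\tau$ and $\beta_\tau$ from $u_a$ and $M_a$ as in Lemma \ref{wall}. For $\tau>0$, the coefficient of $t^0$ in \eqref{F} has the unique smooth solution
\[
\phi_\tau=-\tfrac12r^2(\alpha_\tau+\alpha_{-\tau}+\beta_\tau+\beta_{-\tau}).
\]
The coefficient of $t^1$ then gives $\beta_\tau=\beta_{-\tau}=\beta_{\tau+h}$. So all the $M_a$ agree, and we subtract this linear map.

Now $z_a=ru_a$, and $V$ has no pole because it is locally bounded. So Lemma \ref{zero} applies to the $\omega$-average of \eqref{E}. Lemma \ref{modes}(2), applied to the coefficient of $r$ in $\av V$ at a generic $y$, finishes the proof.
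\end{proof}

\section{Proofs of the main theorems}

\subsection{Rigidity at infinity}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Let $x_\perp$ be the component of $x$ orthogonal to the spine. Let $q=|z|^4+\sum q_i^2$, where the $q_i$ are homogeneous generators of the ideal of $C$ in $\RR^{3+\ell}$. On Whitney balls $q$ is comparable to $(|V|+|z|^2)^2$, up to powers of $r$. By Theorem \ref{moments},
\begin{equation}\label{order}
\int|x_\perp|^{2M}q\,e^{-|x|^2}d\mu_\epsilon
\end{equation}
vanishes at $\epsilon=0$ to a positive integer order, or to infinite order. By scaling, this order does not depend on the width of the Gaussian, so it is nondecreasing in $M$. Call its limit $2o$.

Let $U_j=\sum_it^{-i}P_{i,2i-j}$, where $P_{i,s}$ is the part of $P_i$ of degree $s$ and $P_0=1$. Then $U_0=G_t*\HG$, and
\begin{equation}\label{formal}
\sum_j\epsilon^jU_j=1\quad\text{on }\epsilon\Sigma,
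\end{equation}
the sum being finite for each power of $t$.

Call a formal series $U$ a \emph{spine series} if $t^{(n-d)/2}U$ solves the heat equation in $\RR^d$ and $e^{|x_\perp|^2/4t}U$ is a polynomial in $x_\perp$. Write such a series as $t^{-3/2}e^{-|x_\perp|^2/4t}H(x_\perp/t,y,t)$. Then $(\partial_t-\Delta_y)H=t^{-2}\Delta_1H$, where $\Delta_1$ acts on the first argument. So the coefficients of the polynomial $e^{\Delta_1/t}H$ solve the heat equation in $y$. It follows that any finite set of $x_\perp$-derivatives of spine series, evaluated on $\Gamma^*$ and multiplied by $e^{r^2/4t}$, lies in $\mathcal W_0(y)$ for one finite dimensional $\mathcal W_0$.

\emph{Suppose that $o<\infty$}, and put $\eta=\epsilon^o$. Proposition \ref{compact} gives a solution $(z,V,m)$. Since \eqref{order} has the same order for two consecutive large $M$, its mass escapes neither to the spine nor to infinity. So $(z,V)\ne0$.

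By \eqref{order}, its rescalings and Lemma \ref{mass}, the deviation of $\mu_\epsilon$ from $\HG$ on Whitney balls is bounded by $\eta$ times powers of $1/r$ and $1+|x|$. Put
\[
T_1=-\dv(z\HG),\qquad T_2=m\HG-\dv(V\HG)+\tfrac12\dv\dv(z\otimes z\,\HG).
\]
Test against a Gaussian times a polynomial which vanishes to a fixed large order on the spine. Taylor's formula gives $\mu_\epsilon=\sqrt\eta\,T_1+o(\sqrt\eta)$ if the polynomial is odd in $z$, and $\mu_\epsilon=\HG+\eta T_2+o(\eta)$ if it is even. By Theorem \ref{moments} these limits do not depend on the subsequence. Hence $z,V,m$ are homogeneous, of degrees $1-o/2$, $1-o$ and $-o$.

The Taylor coefficients of $e^{|x|^2/4t}G_t*\mu_\epsilon$ are Gaussian moments. Splitting each $U_j$ into its odd and even parts in $z$, we conclude that
\[
U_j^{\rm odd}\ (j<o/2),\qquad U_{o/2}^{\rm odd}-G_t*T_1,\qquad U_j^{\rm even}\ (0<j<o),\qquad U_o^{\rm even}-G_t*T_2
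\]
are spine series. Here $U_j=0$ if $j$ is not an integer.

Evaluate \eqref{formal} at a point of $\epsilon\Sigma$ which projects to $x\in\Gamma^*$, expand about $x$, and divide by $\eta$. For each power of $t$, the result is $J(x,t)+o(1)$ plus a combination of finitely many fixed derivatives of spine series. The coefficients of this combination may be unbounded, but a finite dimensional space of formal series is closed. So the solution satisfies (G2).

By Theorem \ref{regular}, $z$ is smooth and homogeneous of degree less than $1$. By Lemma \ref{wall} it is a constant, which is zero unless $o=2$. A constant does not enter \eqref{L} or \eqref{J}. So by Proposition \ref{linear}, $V$ is a translation, which is zero unless $o=1$. Thus $o\in\{1,2\}$, and translating $\mu$ makes the limit vanish and increases $o$. After at most two translations we have $o=\infty$.

\emph{Suppose that $o=\infty$.} Then every $U_j$ with $j\ge1$ is a spine series. If $\Sigma\supset\Gamma$, comparing masses of balls gives $\mu=\HG$. Otherwise, since $\Sigma$ is analytic, it meets some component of $\Gamma^*$ in a null set. By Lemma \ref{mass}, for almost every $x$ in this component the semialgebraic set
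\[
\{(\epsilon,x'):\ \Pi x'=x,\ 0<|x'-x|\le\epsilon,\ P_j(x'/\epsilon)=0\text{ for all }j\geq1\}
\]
accumulates at $(0,x)$. By curve selection it contains an arc ending there on which $|V|+|z|^2\ge\epsilon^s$ for some integer $s$. One value of $s$ works for a set of $x$ of positive measure.

Expand \eqref{formal} along the arc and divide by $|V|+|z|^2$. As before, we find $(q_*,V_*)\ne0$ with
\[
e^{r^2/4t}\big(D(x,t)V_*-q_*/4t\big)\in\mathcal W_0(y).
\]
This linear condition has analytic coefficients, so it has an analytic solution $(q_*,V_*)\ne0$ on an open set. That contradicts \eqref{D} and Lemmas \ref{sep} and \ref{telescope}.
\end{proof}

\subsection{Separation}

\begin{proof}[Proof of Theorem \ref{separation}]
By Theorem \ref{rigidity}, it suffices to show that conical uniform measures $\mu_i\to\HG$ are eventually congruent to $\HG$.

Let $\beta(x,\rho)$ be the infimum, over $n$-planes $P$, of $\sup_{\Sigma\cap B(x,\rho)}\dist(\cdot,P)/\rho$. Choose $c_0>0$ and then $A\ge1$ so that, on $\Gamma$, we have $\beta(x,\rho)\ge4c_0$ within distance $\rho/2$ of the spine and $\beta(x,2\rho)<c_0/4$ beyond distance $A\rho$. Call $(x,\rho)$ \emph{singular} if $x\in\Sigma$ and $\beta(x,\rho')\ge c_0$ for all $\rho'\ge\rho$.

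For a congruent copy $\Gamma'$ of $\Gamma$, let $\pi'$ be the projection onto its affine span. Define the excess
\[
E(x,\rho)=\inf_{\Gamma'}\ \sup_{x'\in\Sigma\cap B(x,4A\rho)}\Big(\frac{|x'-\pi'x'|^2}{\rho^2}+\frac{\dist(\pi'x',\Gamma')}\rho\Big),
\]
where the spine of $\Gamma'$ must pass within $2A\rho$ of $x$. If $(x,\rho)$ is singular and $E$ is small, then \eqref{fill} shows that $\Sigma$ is Hausdorff close to an optimal $\Gamma'$, whose spine passes within $(A+o(1))\rho$ of $x$.

We need to compare two nearby copies of $\Gamma$. Suppose that at unit scale $\Sigma$ has excess at most $\eta$ relative to both, above a fixed open subset of each sheet. These subsets affinely span $L$, so a motion of size $O(\sqrt\eta)$ in the normal directions identifies the two spans. A Killing field of $L$ which is tangent to $\Gamma$ on these subsets preserves $\Gamma$, so a further motion of size $O(\eta)$ identifies the two copies. In particular, on the whole ball each excess is at most a constant times the other, plus $C\eta$.

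Let $M_i$ be the supremum of $\min(1,\rho/|x|)^{1/2}E(x,\rho)$ over the singular pairs of $\mu_i$. If $M_i=0$, we are done by \eqref{fill}. Otherwise choose $(x_i,\rho_i)$ attaining half of $M_i$, and rescale it to $(0,1)$. Put $\eta_i=E(0,1)$. By maximality,
\begin{equation}\label{max}
\begin{aligned}
E(0,R)&\le2\eta_i&&\text{for }R\ge1,\\
E(0,R)&\le2\eta_iR^{-1/2}&&\text{for }1\le R\le|x_i|/\rho_i,\\
E(x,\sigma)&\le C\eta_i\sigma^{-1/2}&&\text{for singular }(x,\sigma)\text{ with }|x|\le5A,\ \sigma\le1 .
\end{aligned}
\end{equation}
Pass to a limit of the rescaled measures. If $|x_i|/\rho_i$ stays bounded, the limit is a translate of $\HG$. If not, \eqref{max} and \eqref{fill} show that its tangent at infinity is congruent to $\HG$, and by Theorem \ref{rigidity} so is the limit. In both cases $\eta_i\to0$.

Place an almost optimal cylinder for $(0,1)$ at $\Gamma$. Comparing cylinders at dyadic scales gives, on $\Sigma_i\cap B(0,R)$,
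\[
|z|\le C\sqrt{\eta_i}\,R\log R,\qquad\dist(\pi x,\Gamma)\le C\eta_iR\log^2R\qquad(R\ge2).
\]
Proposition \ref{compact} gives a solution, which we claim satisfies (G1). Up to powers of $R$, Lemma \ref{mass} bounds the contribution of a Whitney ball of size $r$ by $C\eta_ir^{n-2}$, and there are $Cr^{3-n}$ such balls. These bounds are summable over dyadic $r$. The remaining tube $r\le C\sqrt{\eta_i}$ has mass $O(\eta_i^{3/2})$. So $G_t*\mu_i=1$ passes to the limit and gives $J=0$.

By Proposition \ref{liouville}, $z$ is affine. After moving the cylinders by $O(\sqrt{\eta_i})$ we may assume that $z=0$. By Proposition \ref{linear}, after moving them by $O(\eta_i)$ we may also assume that $V=0$. The excess relative to the new cylinders is $o(\eta_i)$ on compact sets that miss the spine.

Fix $\sigma>0$. By the first line of \eqref{max}, the pairs $(x,\sigma)$ with $|x|\le5A$ and $x\in\Sigma_i$ close to the spine are singular for large $i$. By the last line and the comparison above, $|z|^2+\dist(\pi x,\Gamma)\le C\eta_i\sigma^{1/2}$ within distance $\sigma$ of the spine. Hence $\eta_i=E(0,1)\le C\eta_i\sigma^{1/2}+o(\eta_i)$, which is false for small $\sigma$.
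\end{proof}

\subsection{The singular set}

\begin{proof}[Proof of Theorem \ref{singular}]
Limits of normalized blow-ups $\mu_{x_i,\rho_i}$ about convergent centers $x_i\in\Sigma$ are $n$-uniform \cite{KT}. Fix a cylinder $\Gamma$ whose spine contains $0$. Let $\theta(x,\rho)$ be the distance from $\mu_{x,\rho}$ to the set of rotations of $\HG$, in a metric for weak convergence. We claim that, for convergent $x_i\in\mathcal S$ and $\rho_i\to0$,
\begin{equation}\label{persist}
\theta(x_i,\rho_i)\to0\quad\Longrightarrow\quad\sup_{\rho\le\rho_i}\theta(x_i,\rho)\to0 .
\end{equation}
Otherwise, stop at the first scale $\sigma_i\ll\rho_i$ where $\theta$ reaches a small $\delta>0$. The limit at that scale has $\theta\le\delta$ at all large scales. By Theorem \ref{separation} it is congruent to $\HG$, and by Lemma \ref{flat} the origin lies on its spine. So $\theta(x_i,\sigma_i)\to0$, a contradiction.

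If $\Gamma$ is tangent at $x_0$, then by Lemma \ref{flat} the rescaled singular points accumulate only on its spine. So \eqref{persist} proves (1). It also shows that $\theta(x,\rho)\to0$ as $\rho\to0$, locally uniformly for singular $x$ near $x_0$.

For (2) it remains to see that every point of the spine is a limit of rescaled singular points. Fix $\delta'\ll\delta$ and let $i$ be large. The compactness argument above shows that, if $\theta(x,\rho')\le\delta$ for $\rho\le\rho'\le\rho_i$, then $\Sigma$ is arbitrarily close at scale $\rho$ to a copy of $\Gamma$. Moving $x$ to a point $x'\in\Sigma$ near the closest point of its spine gives $\theta(x',\rho/2)\le\delta'$. Start near the given point of the spine and iterate. Each displacement is a small multiple of the current scale, so the hypothesis is preserved. The limit point has $\theta\le\delta$ at all scales below $\rho_i$, so it is singular. This proves Reifenberg flatness, and \cite{R} gives the manifold structure.

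By Lemma \ref{flat} and \eqref{persist}, under blow-up the points of $\mathcal S\setminus\mathcal S_0$ accumulate only on the corresponding set of the limit. Suppose that $\mathcal H^s(\mathcal S\setminus\mathcal S_0)>0$ for some $s>n-4$. Federer's dimension reduction, exactly as in \cite{N2,N3}, then gives a uniform cone with $n-3$ translation symmetries whose vertex lies in this set. Such a cone is flat or a cylinder, which is a contradiction.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We prove Theorem \ref{regular} through a series of claims. Where $z$ is regular, each $\Psi_j$ has at most a simple pole on the wall. For $j\ge2$, a pole of $\Psi_j$ would give $\Psi_{j+1}$ a triple pole by \eqref{rec}. So these $\Psi_j$ are smooth there.

\begin{claim}\label{energy}
Let $B\subset\RR^{1+k}$ be a ball of radius $\rho$ such that $z$ is regular and $|r|\le C\rho$ on $2B$. Then
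\[
\rho^{2j}\sum_{i\le j}\int_B\|\nabla^{j-i}g_i\|^2\le C_j\int_{2B}\big(\rho^2\|z\|^2+\rho^2r^2\bar m+\rho^5|\Psi_2|\big).
\]
If $B$ is centered on the wall and $\Psi_2=-2\Delta w$ holds across it, the last term can be replaced by $\rho^2|rw|$.
\end{claim}

\begin{proof}
This is clear for $j\le1$. For $j\ge2$, \eqref{rec} gives
\[
\Theta_j=\frac{r\Delta^jQ}{2\cdot j!}+\frac{r\Delta^{j-2}\Psi_2}{(j-1)!}.
\]
Multiply by $(-1)^j\chi^2$, where $\chi$ is a high power of a cutoff, and integrate by parts. The left side becomes $\sum_i\int\chi^2\|\nabla^{j-i}g_i\|^2/(j-i)!$, plus terms that are absorbed or bounded by induction on $j$. On the right, move all derivatives onto $r\chi^2$. For the last assertion take $\chi$ even in $r$, so that $\Delta^{j-1}(r\chi^2)=O(|r|\rho^{2-2j})$.
\end{proof}

The setting of the remaining claims is as follows. Let $A$ be a small connected analytic submanifold of the wall, of codimension $p$ in $\RR^{1+k}$, and suppose that near $A$ the map $z$ is regular off $A$. We show that $z$ is regular at generic points of $A$.

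We use Fermi coordinates $(u,\zeta)$, with $u\in A$ and $\zeta=(r,\zeta')=\rho\theta\in\RR^p$, where $\theta\in\Sp^{p-1}$. Then $\Delta=\Delta_\zeta+\Delta'$. The operator $\Delta'$ has smooth coefficients and commutes with $r$. It is the sum of a first order operator in $\zeta'$ and a second order operator in $\partial_u$ and the rotation fields of $\zeta'$.

\begin{claim}\label{expand}
For generic $u$ and some $M$, the function $\rho^Mz$ is smooth in $(\rho,\theta,u,\omega)$ up to $\rho=0$. The same holds for $V$ on the part of $\Sp^{p-1}$ where $r\ne0$.
\end{claim}

\begin{proof}
By \L ojasiewicz's inequality, each derivative of $z$ is bounded by a power of $\rho^{-1}$. Claim \ref{energy} and Sobolev's inequality improve this to
\begin{equation}\label{angular}
|\nabla_{\theta,\omega}^j\partial^\alpha z|\le C_{j,\alpha}\rho^{-M_\alpha},
\end{equation}
with $M_\alpha$ independent of $j$. By \eqref{solve}, $V$ satisfies the same bounds where $|r|\ge c\rho$.

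Write $\rho^Mz=P/(R_0+\rho R_1)$, with $P,R_0,R_1$ analytic and $R_0=R_0(u,\theta,\omega)\not\equiv0$. Take $u$ with $R_0(u,\cdot)\not\equiv0$. Given $\alpha$, choose $\delta>0$ so small that $|\partial^\alpha(\rho^Mz)|\le C\rho^{-1/2}$ where $|R_0|\ge\rho^\delta$. The complementary set of $(\theta,\omega)$ has measure $O(\rho^{c\delta})$. So for small $\delta'$ it fills less than half of any ball of radius $\rho^{\delta'}$. On such a ball, \eqref{angular} shows that $\partial^\alpha(\rho^Mz)$ is within $1$ of a polynomial of fixed degree. By Remez's inequality the bound $C\rho^{-1/2}$ holds everywhere. Integrating in $\rho$ shows that all derivatives are bounded. The proof for $V$ is the same.
\end{proof}

Thus $z$ and the $g_i$ have expansions in terms homogeneous in $\zeta$. A term of degree $s\in\mathbb Z$ has parity $(-1)^s$, since $(\rho,\theta)$ and $(-\rho,-\theta)$ represent the same point. If $z$ has a term of negative degree, let $\gamma$ be its lowest degree. Otherwise let $\gamma\ge0$ be the least integer such that, for some $i$ and some generic $u$, the term of $g_i$ of degree
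\[
s_i=1+\gamma-i
\]
is not a polynomial. If there is no such $\gamma$, then $z$ is regular. So we must rule out every value of $\gamma$. We work at a point $u$ where the term in question is present.

We use two identities. Here $(x)_m=x(x+1)\cdots(x+m-1)$, and $\int$ denotes the integral over $\Sp^{p-1}$. If $Y_l$ is a spherical harmonic of degree $l$ on $\Sp^{p-1}$ and $\alpha=(l-s)/2$, then
\begin{equation}\label{T}
\frac{(-\Delta_\zeta)^m}{m!}(\rho^sY_l)=T_m\rho^{s-2m}Y_l,\qquad T_m=\frac{4^m}{m!}(\alpha)_m\Big(\alpha+s+\frac p2-1\Big)^{\underline m}.
\end{equation}
If $f$ is homogeneous of degree $s$, then
\begin{equation}\label{mean}
\int r\Delta_\zeta f=(s-1)(s+p-1)\int rf,\qquad\int\partial_rf=(s+p-1)\int rf .
\end{equation}

\begin{claim}\label{positive}
The case $\gamma\ge0$ does not occur.
\end{claim}

\begin{proof}
Put $j=\gamma+2$, and let $z_\gamma$ be the term of $z$ of degree $\gamma$.

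Suppose first that $p=1$. Then $g_0,\dots,g_{j-1}$ are smooth, $\|g_j\|^2\sim c\,r^{-2}$ with $c>0$, and $\|g_{j+1}\|^2=c'r^{-4}+O(r^{-3})$ with $c'\ge0$. If $\gamma\ge2$, then $\Psi_\gamma$ and $\Psi_{\gamma+1}$ have at most simple poles. By \eqref{rec}, $\Psi_\gamma$ is then smooth, and so is $\Psi_j$, which is false. If $\gamma\le1$, the coefficient of $r^{-5}$ in $j\Psi_{j+1}=\Delta\Psi_j$ gives $jc'+(12-2j)c=0$, which is also false.

Now let $p\ge2$. Let $\mathcal P_s$ be the class of expansions in terms $\rho^\delta Y_l$, with $l\equiv\delta$ mod $2$, each of which is a polynomial or has $l+\delta\ge2s+2$. This class contains every expansion whose non-polynomial terms have degree at least $s$. Multiplication by a coordinate raises $\delta$ by one and changes $l$ by one, so $\mathcal P_s$ is a module over the smooth functions. The description of $\Delta'$ shows that $\Delta_\zeta$ and $\Delta'$ map $\mathcal P_s$ into $\mathcal P_{s-1}$. Elements of $\mathcal P_{-1}$ have no radial term of degree $-2$, and elements of $\mathcal P_{-2}$ have none of degree $-4$.

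Write $g_i$ as a polynomial in $\zeta$ plus $g_i'$, where $g_i'$ starts in degree $s_i$ and has only harmonics $l>s_i$ in that degree. Let $w_{il}\ge0$ be the squared norms of these harmonics. Since $g_i\in\mathcal P_{s_i}$ and $j-i=s_i+1$, replacing $g_i$ by $g_i'$ changes $\Theta_j$ by an element of $\mathcal P_{-1}$, and $\Theta_{j+1}$ by an element of $\mathcal P_{-2}$. After this replacement they start in degrees $-2$ and $-4$. Also $Q\in\mathcal P_{\gamma+1}$, so $r\Delta^{j+1}Q\in\mathcal P_{-2}$.

By \eqref{rec}, $j\Theta_{j+1}-r\Delta(\Theta_j/r)$ is a constant multiple of $r\Delta^{j+1}Q$. Take its radial term of degree $-4$ and use \eqref{mean}. With $X_{j'}=\sum_{i\le j'}\sum_lw_{il}T_{j'-i}$, we get
\[
jX_{j+1}=4(p-4)X_j .
\]
In each term of $X_j$ we have $\alpha\ge1$ and $m=s_i+1$. So $T_m>0$ and
\[
\frac{T_{m+1}}{T_m}=\frac{4(\alpha+m)(\alpha+p/2-2)}{m+1}\ge2(p-2).
\]
Thus $jX_{j+1}\ge4(p-2)X_j$. This forces $X_j=0$, so $w_{il}=0$ for $i\le j$. In particular $B_jz_\gamma=0$, and hence $w_{il}=0$ for $i>j$ as well. This contradicts the choice of $\gamma$.
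\end{proof}

\begin{claim}\label{negative}
If $\gamma<0$, then $p=-2\gamma$. In that case the leading terms satisfy $\Delta_\zeta^2g_0=\Delta_\zeta g_1=g_2=0$ and $\int r\Psi_2=0$, and $|\zeta|^2z_\gamma$ is a polynomial in $\zeta$.
\end{claim}

\begin{proof}
Replace all functions by their leading terms, so that $g_i$ has degree $s_i$. Let $w_{il}$ be the squared norms of the harmonics of $g_i$, and put $\nu=\gamma+p/2$. Then
\[
X_j:=(-1)^j\int\Theta_j=\sum_{i\le j}\sum_lw_{il}T_{j-i},\qquad X_0>0 .
\]
Let $Y_j=(-1)^j\int r\Psi_j$. By \eqref{rec} and \eqref{mean}, for $j\ge2$,
\begin{equation}\label{hyper}
X_j=\frac{X_0}2\,\frac{4^j(-\gamma)_j\,\nu^{\underline j}}{j!}+Y_j,\qquad jY_{j+1}=4(j-\gamma)(\nu-j)Y_j .
\end{equation}

We first show that both sequences on the right terminate. Put $c=\frac12-\nu$ and
\[
S(v)=\sum_j\frac{X_j\,(v/4)^j}{\Gamma(j+c)},
\]
where $\Gamma(\cdot)$ is Euler's function. By \eqref{hyper}, $S$ is a sum of hypergeometric functions, analytic for $|v|<1$ and along $v>0$. If either sequence fails to terminate, the terms of $S(-1)$ are asymptotic to a non-zero multiple of $j^{-\gamma-3/2}$ or of $j^{-\gamma-1/2}$. Since $\gamma\le-1$, $S$ is then unbounded as $v\downarrow-1$.

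Put $v=\sinh^2\vartheta$ and $x=\cosh\vartheta$, and let $I^\sigma$ be the Riemann--Liouville integral in $x$ from $1$. For the harmonic $(i,l)$ we have $T_m=(-4)^m(\alpha)_m(\alpha')_m/m!$, where $\alpha+\alpha'=c+i-\frac12$ and $\alpha-\alpha'=\lambda:=l+p/2-1$. The Mehler--Dirichlet formula for Legendre functions (see \cite{Ko}) says that
\[
\sum_m\frac{T_m\,(v/4)^{m+c+i-1}}{\Gamma(m+c+i)}=C_i\,I^{i-\nu}\Big[\frac{\cosh\lambda\vartheta}{\sinh\vartheta}\Big],\qquad C_i=\frac{2^{3/2-c-i}}{\sqrt\pi}.
\]
For general $c$ this is read by analytic continuation, as a series in the distributions $(x-1)_+^{\sigma-1}/\Gamma(\sigma)$. With the same convention, we obtain the identity of formal series
\[
H:=I^{1+\nu}\big[(v/4)^{c-1}S(v)\big]=\sum_{i,l}C_iw_{il}\,I^{i+1}\Big[\frac{\cosh\lambda\vartheta}{\sinh\vartheta}\Big].
\]
Since $If=\int_0^\vartheta f\sinh$, the right side is an odd power series in $\vartheta$ with nonnegative coefficients. The left side converges near $0$ and continues analytically along $\vartheta>0$. By Pringsheim's theorem $H$ is entire. So $(x-1)^{-1/2}H$ is holomorphic for $|x-1|<2$. Applying $I^{-1-\nu}$ shows that $S(x^2-1)$ is bounded as $x\downarrow0$. Hence both sequences terminate.

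It follows that $\nu$ is a nonnegative integer, that $Y_2=0$ if $\nu\le1$, and that $X_j=0$ for $j\ge\max(2,\nu+1)$. If $\nu\ge1$, take $j=\nu+1$. Then $m=s_i+p/2$, so each $T_m=4^m(\alpha)_m^2/m!$ is nonnegative. For $i=0$ it is positive unless $l=s_0=0$. So $g_0=rz_\gamma$ is constant, hence zero, a contradiction.

Thus $\nu=0$. The three kinds of terms in $X_2=0$ are $8\alpha^2(\alpha^2-1)w_{0l}$, $4\alpha(\alpha-1)w_{1l}$ and $w_{2l}$, where $\alpha$ is a nonnegative integer. So $g_2=0$, and only $\alpha\le1$ occurs in $g_0$ and $g_1$. The assertions follow from \eqref{T}.
\end{proof}

For $p=1$ every $\gamma$ is now excluded. So near $(0,y)$, for generic $y$, the map $z$ is regular and $r^MV$ is smooth. There $w$ has no pole, because $\Delta w$ is smooth. Hence $r\bar e=rw-r^2\bar m$ is smooth. For $\tau>0$, the coefficient of $t^0$ in \eqref{F} says that $\phi_\tau(\tau r,y)+\tau^2\phi_\tau(r,y)$ is smooth, so $\phi_\tau$ has no pole. Neither does $\phi_0=r\bar e-\sum_{\tau>0}\phi_\tau$. Lemma \ref{zero} now gives \eqref{F} for $\tau=0$. This proves the second assertion of Theorem \ref{regular}, which we use for the remaining case.

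\begin{claim}
The case $p=-2\gamma$ does not occur.
\end{claim}

\begin{proof}
We compute in two ways the term of degree $2\gamma-4$ in $\Delta^2(r\bar e)=\sum_\tau\Delta^2\phi_\tau$, on the set $r\ne0$. By Claim \ref{negative}, the leading part of $K^bz$ has no term in $t^2$. So for $\tau>0$, \eqref{F} shows that $\Delta^2\phi_\tau$ has no term of this degree.

For $\tau=0$, the coefficients of $t^0$ and $t^1$ in \eqref{F} give $\phi_0(0,y)=0$ and
\[
2\phi_0=-r^2(\Delta\phi_0)(0,y)-\sum_{\tau_{ab}=0}\av\Big(z_a\cdot\big[r\,\Delta(rz_b)(0,y)-NB_1z_b(0,y)\big]\Big).
\]
Let $\phi$ be a term of $\phi_0$ of degree at most $2\gamma$. By this formula and Claim \ref{negative}, $|\zeta|^2\phi$ is a polynomial in $r$ for $\zeta'\ne0$, and it vanishes at $r=0$. By Claim \ref{expand} it is smooth for $r\ne0$, so its coefficients are smooth in $\zeta'$. Being homogeneous of degree at most $2\gamma+2\le0$, it is zero. So $\Delta^2(r\bar e)$ has no term of degree $2\gamma-4$.

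On the other hand, $\Delta^2(r\bar e)=r\Delta f+4\partial_rf$, where $f=\Delta\bar e=-\frac12\Psi_2-\Delta(r\bar m)$. Pass to the leading term of $f$, which has degree $-p-3$, and take finite parts at $r=0$. Claim \ref{negative} and \eqref{mean} give
\[
\int(r\Delta_\zeta f+4\partial_rf)=4p\int rf=-8p(p+2)\int r^2\bar m .
\]
This is negative, because $\tilde m=\frac12|\nabla z|^2$ and $z_\gamma$ is not constant. We have reached a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{regular}]
We show by induction on $\dim A$ that $z$ is regular on all of $A$ whenever it is regular off $A$ near $A$. By the claims it is regular outside a proper analytic subset of $A$. Stratify this subset, and remove its strata in order of decreasing dimension using the induction hypothesis. Taking $A$ to be an open subset of the wall proves the theorem.
\end{proof}

\begin{thebibliography}{KoP}

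\bibitem[BL]{BL} M. Badger and S. Lewis, \emph{Local set approximation: Mattila--Vuorinen type sets, Reifenberg type sets, and tangent sets}, Forum Math. Sigma 3 (2015).

\bibitem[BM]{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988), 5--42.

\bibitem[H]{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators}, vols. I and III, Springer.

\bibitem[K]{K} M. Kashiwara, \emph{Vanishing cycle sheaves and holonomic systems of differential equations}, Lecture Notes in Math. 1016 (1983), 134--142.

\bibitem[KT]{KT} C. Kenig and T. Toro, \emph{Free boundary regularity for harmonic measures and Poisson kernels}, Ann. of Math. 150 (1999), 369--454.

\bibitem[KiP]{KiP} B. Kirchheim and D. Preiss, \emph{Uniformly distributed measures in Euclidean spaces}, Math. Scand. 90 (2002), 152--160.

\bibitem[Ko]{Ko} T. Koornwinder, \emph{Jacobi functions and analysis on noncompact semisimple Lie groups}, in Special Functions: Group Theoretical Aspects and Applications, Reidel, 1984, 1--85.

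\bibitem[KoP]{KoP} O. Kowalski and D. Preiss, \emph{Besicovitch-type properties of measures and submanifolds}, J. Reine Angew. Math. 379 (1987), 115--151.

\bibitem[L]{L} S. Lewis, \emph{Singular points of H\"older asymptotically optimally doubling measures}, arXiv:1301.1993.

\bibitem[N1]{N1} A. D. Nimer, \emph{Conical $3$-uniform measures: a family of new examples and characterizations}, arXiv:1608.02604.

\bibitem[N2]{N2} A. D. Nimer, \emph{A sharp bound on the Hausdorff dimension of the singular set of a uniform measure}, arXiv:1510.03732.

\bibitem[N3]{N3} A. D. Nimer, \emph{Singular sets of uniformly asymptotically doubling measures}, arXiv:1809.08941.

\bibitem[P]{P} D. Preiss, \emph{Geometry of measures in $\RR^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987), 537--643.

\bibitem[PTT]{PTT} D. Preiss, X. Tolsa and T. Toro, \emph{On the smoothness of H\"older doubling measures}, Calc. Var. Partial Differential Equations 35 (2009), 339--363.

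\bibitem[R]{R} E. R. Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. 104 (1960), 1--92.

\bibitem[S]{S} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.

\bibitem[T]{T} X. Tolsa, \emph{Uniform measures and uniform rectifiability}, J. London Math. Soc. 92 (2015), 1--18.

\end{thebibliography}
\end{document}
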